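\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[linktocpage]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\Aff{\mathbb{A}}
\newcommand\fX{\mathfrak{X}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Non-algebraic torsion classes on unirational fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth projective unirational fourfolds, given by explicit equations over $\QQ$, which carry non-algebraic torsion classes of degree four. The dimension is the smallest possible. As an application, the integral Hodge conjecture fails for the very general deformation of these fourfolds. More generally, in every dimension $d\geq 4$ we find unirational varieties with torsion classes of degree $d$ that are not supported in codimension two.
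\end{abstract}
\maketitle

\section{Introduction}

For a smooth complex projective variety $X$, let $Z^{2k}(X)$ be the quotient of the group of integral Hodge classes in $H^{2k}(X,\ZZ)$ by the subgroup of algebraic classes. The integral Hodge conjecture in degree $2k$ is the assertion that $Z^{2k}(X)=0$. Every torsion class of even degree is a Hodge class, and it remains one on every deformation of $X$. The first counterexamples, due to Atiyah and Hirzebruch \cite{AH62}, were of this kind.

Suppose now that $X$ is rationally connected. The conjecture holds if $\dim X=3$, by Voisin \cite{Vo06}. It holds for curve classes in every dimension, by recent work of Hu and Wu \cite{HW26} (see also Tian and Xu \cite{TX26}), which answers a question of Soul\'e and Voisin \cite{SV05}. The first remaining case is that of degree four classes on a fourfold. Colliot-Th\'el\`ene and Voisin \cite{CV12} proved that $Z^4(X)=0$ if $X$ is fibered in quadrics over a surface. Li and Tian \cite{LT16} gave a geometric proof for suitable one-parameter families of quadric surface bundles over a curve, using the Abel--Jacobi method of \cite{Vo13}. In the other direction, Schreieder \cite{Sch19} found unirational fourfolds with $Z^4(X)\neq 0$. His argument produces an unramified cohomology class of the function field. It does not decide whether a non-algebraic Hodge class on such a fourfold can be torsion.

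We show that it can. Let
$$\delta: H^{k}(X,\ZZ/2)\longrightarrow H^{k+1}(X,\ZZ)$$
denote the Bockstein homomorphism.

\begin{theorem}\label{thm:A}
Let $d\geq 4$ and $r\geq 1$. There is a smooth projective variety $X$ of dimension $d$, defined over $\QQ$ and unirational over $\CC$, and a subgroup $A\cong(\ZZ/2)^r$ of $H^{d-1}(X,\ZZ/2)$, such that for every nonzero $\alpha\in A$:
\begin{enumerate}
\item $\alpha$ is nonzero on every nonempty Zariski open subset of $X$;
\item the $2$-torsion class $\delta\alpha\in H^d(X,\ZZ)$ is nonzero on the complement of every closed algebraic subset of codimension at least two.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:B}
For every $r\geq1$ there is a smooth projective unirational complex fourfold $X$, defined over $\QQ$, with the following properties.
\begin{enumerate}
\item $H^4(X,\ZZ)$ contains a subgroup $(\ZZ/2)^r$ in which no nonzero class is algebraic.
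\item Let $\fX\rightarrow B$ be a smooth projective family over an irreducible variety, having $X$ as a fiber. Then {\rm(1)} holds for the very general fiber.
\item $X$ is fibered over $\PP^1$ in rational threefolds, and over $\PP^1\times\PP^1$ in rational surfaces.
\end{enumerate}
\end{theorem}

For $r=1$, the fourfold is a smooth projective model of the subvariety of $\Aff^7$ given by
\begin{align*}
y^2&=x(x-1)(x-s),\\
w^2&=(z-3)(z-4)(z-8)(z-9)(z-s),\\
u^2&=xv^2+(s-2)(s-7).
\end{align*}
The non-algebraic class is $\delta\alpha$, where $\alpha$ extends the symbol $\bigl(x,\frac{z-4}{z-3},\frac{s-2}{s-1}\bigr)$.

Together with \cite{HW26}, this determines the dimensions and degrees in which torsion classes on rationally connected varieties must be algebraic.

\begin{corollary}\label{cor:C}
There is a smooth projective rationally connected complex variety of dimension $d$ with a non-algebraic torsion class of degree $2k$ if and only if $2\leq k\leq d-2$.
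\end{corollary}

\begin{remark}
The classes in Theorem \ref{thm:B} are not detected by the Atiyah--Hirzebruch obstruction. Indeed, $X$ is simply connected, so $H^7(X,\ZZ)=0$, and all differentials leaving $H^4(X,\ZZ)$ in their spectral sequence vanish. Part (3) shows that the positive results of \cite{CV12,LT16} do not extend to arbitrary rational fibers, even for torsion classes. Theorem \ref{thm:A}(2) is optimal, because every torsion class is supported on a divisor \cite[Th\'eor\`eme 3.1]{CV12}.
\end{remark}

\begin{remark}
Several ideas are taken from earlier work. Our varieties are birational to conic bundles whose discriminant has two disjoint parts, as in Artin and Mumford \cite{AM72}. The use of symbols of higher degree goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CO89}. Unirational $d$-folds with nonzero unramified cohomology in degree $d-1$ are due to Schreieder \cite{Sch19}, and so is the idea of proving non-vanishing by specializing to a conic bundle with a section. Benoist and Ottem \cite{BO20} and Colliot-Th\'el\`ene \cite{CT19}, the latter using a method of Gabber, obtained non-algebraic torsion classes by taking a product with a curve of positive genus. Reduction modulo a prime was used to get examples over number fields in \cite{To13}.

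Here the product with a curve is replaced by a fiber product with a pencil of curves, which can be unirational. The main point is that the resulting symbol still extends to a cohomology class on the whole projective variety. This is stronger than being unramified, and it is what yields torsion.
\end{remark}

\begin{remark}
Our classes have order two. We do not know whether a rationally connected fourfold can carry a non-algebraic torsion class of odd order, or whether there are Fano examples of dimension four.
\end{remark}

\subsection*{Organization of the paper}
Section 2 contains a criterion for a torsion class to be non-algebraic, and a criterion for a cup product to extend across the fibers of a map to $\PP^1$. In Section 3 we define the varieties and prove that they are unirational. In Section 4 we show that certain symbols extend (Theorem \ref{thm:extend}) and are linearly independent (Theorem \ref{thm:nonzero}). The results above are deduced in Section 5.

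\section{Torsion classes and unramified cohomology}

\subsection{Notation and conventions}
Cohomology of a complex variety is singular cohomology, with coefficients in $\ZZ/2$ unless others are indicated. For a field $K$ of characteristic different from $2$, we write $H^k(K)$ for Galois cohomology with coefficients in $\ZZ/2$. If $X$ is an irreducible complex variety, the comparison theorem identifies $H^k(\CC(X))$ with the direct limit of the groups $H^k(U)$ over all nonempty Zariski open sets $U\subseteq X$.

A nowhere vanishing function $h$ defines a class $(h)\in H^1$, the class of the double cover obtained by adjoining $\sqrt h$. We write $(h_1,\dots,h_k)$ for $(h_1)\cup\dots\cup(h_k)$. Suppose that $K$ has a discrete valuation with uniformizer $\pi$ and residue characteristic different from $2$. The residue map satisfies
\begin{equation}\label{eq:residue}
\partial(h_1,\dots,h_k,\pi)=(\bar h_1,\dots,\bar h_k)
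\end{equation}
for units $h_1,\dots,h_k$. In particular, a symbol of units which vanishes over $K$ also vanishes over the residue field.

\subsection{The criterion of Colliot-Th\'el\`ene and Voisin}
For $X$ smooth and projective, the group $H^k_{nr}(X,\ZZ)$ consists of the elements of $\varinjlim_U H^k(U,\ZZ)$ with zero residue along every prime divisor of $X$; see \cite{BO74}. We use the following consequence of the Bloch--Kato conjecture.

\begin{theorem}[{\cite[Proposition 3.3]{CV12}}]\label{thm:CV}
If $X$ is a smooth projective rationally connected complex variety, then $H^k_{nr}(X,\ZZ)=0$ for all $k>0$.
\end{theorem}

\begin{corollary}\label{cor:criterion}
Let $X$ be as above, let $k>0$, and let $\alpha\in H^k(X)$ have nonzero image in $H^k(\CC(X))$. Then $\delta\alpha$ is nonzero on $X\setminus Z$ for every closed algebraic subset $Z$ of codimension at least two.
\end{corollary}

\begin{proof}
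If $\delta\alpha$ vanishes on $U=X\setminus Z$, then $\alpha|_U$ is the reduction of a class $\tilde\alpha\in H^k(U,\ZZ)$. Since $U$ meets every prime divisor of $X$, the class $\tilde\alpha$ defines an element of $H^k_{nr}(X,\ZZ)=0$. Hence $\tilde\alpha$, and with it $\alpha$, vanishes on a nonempty Zariski open set. This is a contradiction.
\end{proof}

\subsection{Extension of cup products}
To apply Corollary \ref{cor:criterion} we need classes defined on all of $X$. We will build them one factor at a time.

\begin{lemma}\label{lem:boundary}
Let $M$ be a smooth complex variety, $h$ a nonzero rational function on $M$, and $\theta\in H^k(M)$. Write $\operatorname{div}(h)=\sum m_jD_j$, let $D=\bigcup D_j$, and let $\nu_j:\widetilde D_j\rightarrow D_j$ be resolutions of singularities. Assume that $\nu_j^*\theta=0$ whenever $m_j$ is odd. Then $\theta\cup(h)\in H^{k+1}(M\setminus D)$ extends to $M$.
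\end{lemma}

\begin{proof}
Let $d=\dim M$. Consider the exact sequence
$$H^{k+1}(M)\longrightarrow H^{k+1}(M\setminus D)\xrightarrow{\ \partial\ }H^{k+2}_D(M)\cong H^{BM}_{2d-k-2}(D).$$
The boundary maps are linear over $H^*(M)$, which acts on the Borel--Moore homology of $D$ by cap product. We have $\partial(h)=\sum m_j[D_j]$ and $[D_j]=\nu_{j*}[\widetilde D_j]$. The projection formula for the proper maps $\nu_j$ gives
$$\partial\bigl(\theta\cup(h)\bigr)=\sum_j m_j\,\nu_{j*}\bigl(\nu_j^*\theta\cap[\widetilde D_j]\bigr)=0.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:extension}
Let $M$ be a smooth complex variety and $f:M\rightarrow\PP^1$ a nonconstant morphism. Let $\Sigma\subset\PP^1$ be finite, let $a,b\in\CC\setminus\Sigma$ be distinct, and let $\theta\in H^k(M\setminus f^{-1}(\Sigma))$. Assume that

\smallskip
\noindent$(\ast)$ for every irreducible component $D$ of $f^*(a)$ or $f^*(b)$, either $D$ has even multiplicity, or $\theta$ pulls back to zero on a resolution of $D$.
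\smallskip

\noindent Then the class $\theta\cup\bigl(\frac{f-a}{f-b}\bigr)$ on $M\setminus f^{-1}(\Sigma\cup\{a,b\})$ extends to $M$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:boundary}, the class extends to a class $\theta'$ on $M'=M\setminus f^{-1}(\Sigma)$. Let $\Delta\subset\PP^1\setminus\{a,b\}$ be a union of disjoint open discs, one around each point of $\Sigma$. The function $\frac{T-a}{T-b}$ has neither zeros nor poles on $\Delta$, so it has a holomorphic square root there. Therefore $\theta'$ restricts to zero on $M'\cap f^{-1}(\Delta)$. By the Mayer--Vietoris sequence for the open cover $M=M'\cup f^{-1}(\Delta)$, there is a class on $M$ which restricts to $\theta'$ on $M'$ and to zero on $f^{-1}(\Delta)$.
\end{proof}

Nothing is assumed about the fibers over $\Sigma$. For this reason we will not need an explicit resolution of singularities.

\section{A family of conic bundles}

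\subsection{The equations}
Fix $d\geq4$ and $r\geq 1$, and put $n=d-3$. Choose pairwise distinct integers
$$e_{i,k}\geq3\qquad(1\leq i\leq n,\ 0\leq k\leq r),$$
and a prime $\ell$ larger than all of them. Thus $\ell$ is odd, and the numbers $0$, $1$, $2$ and $e_{i,k}$ are pairwise distinct modulo $\ell$. Set
$$q_i(T)=\prod_{k=0}^r(T-e_{i,k}),\qquad p_i(T)=q_i(T)\,q_i(T-\ell).$$
Let $R_i\subset\CC$ be the set of roots of $p_i$. These roots are simple. The sets $R_1,\dots,R_n$ are pairwise disjoint and do not meet $\{0,1,2\}$. On the other hand, $p_i\equiv q_i^2$ modulo $\ell$.

Take coordinates $s,x,y,u,v,z_1,\dots,z_n,w_1,\dots,w_n$, and put $z_{n+1}=s$. Let $W\subset\Aff^{2n+5}_{\ZZ}$ be defined by
\begin{align}
y^2&=x(x-1)(x-s),\label{eq:E}\\
w_i^2&=p_i(z_i)\,(z_i-z_{i+1})\qquad(1\leq i\leq n),\label{eq:C}\\
u^2&=xv^2+(s-2)(s-2-\ell).\label{eq:Q}
\end{align}

\begin{lemma}\label{lem:integral}
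For every field $F$ of characteristic different from $2$, the scheme $W_F$ is integral of dimension $d$.
\end{lemma}

\begin{proof}
The coordinate ring of $W_F$ is a free module over $F[s,x,v,z_1,\dots,z_n]$, obtained by adjoining square roots of the $n+2$ right hand sides. These are divisible, respectively, by the irreducible polynomials
$$x-s,\qquad z_i-z_{i+1},\qquad xv^2+(s-2)(s-2-\ell).$$
Each of these polynomials divides its own right hand side exactly once and divides no other. So the right hand sides are independent modulo squares, and the coordinate ring embeds in a field by Kummer theory.
\end{proof}

Take a projective resolution of the closure of $W_\QQ$ in $(\PP^1)^{2n+5}$, and let $X$ be the associated complex variety. It is smooth, projective and irreducible of dimension $d$. Every coordinate function defines a morphism $X\rightarrow\PP^1$.

\subsection{Unirationality}
In terms of $\eta=y/(x(x-1))$ and $\omega_i=w_i/p_i(z_i)$, equations \eqref{eq:E} and \eqref{eq:C} become
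$$s=x-x(x-1)\eta^2,\qquad z_{i+1}=z_i-p_i(z_i)\,\omega_i^2.$$
Hence the field $L=\CC(z_1,\omega_1,\dots,\omega_{n-1})$ contains $z_1,\dots,z_n$. Write $z=z_n$, $\omega=\omega_n$ and $p=p_n$. Then $\CC(X)=L(x,\eta,\omega,u,v)$, and comparing the two expressions for $s$ gives
\begin{equation}\label{eq:conic}
x(x-1)\eta^2-p(z)\,\omega^2=x-z.
\end{equation}
Thus $X$ is birational to a tower of two conic bundles, \eqref{eq:conic} and \eqref{eq:Q}, over a rational variety.

\begin{lemma}\label{lem:unirational}
The variety $X$ is unirational.
\end{lemma}

\begin{proof}
Let $K$ be the field obtained from $\CC(X)$ by adjoining $\xi=\sqrt x$ and $\zeta=\sqrt{x-1}$. Put $\tau=\xi+\zeta$, so that $2\xi=\tau+\tau^{-1}$ and $2\zeta=\tau-\tau^{-1}$. With $\rho=2\tau\xi\zeta\eta$ and $\lambda=2\tau\omega$, equation \eqref{eq:conic} becomes
\begin{equation}\label{eq:chatelet}
\rho^2-p(z)\lambda^2=\tau^4+(2-4z)\tau^2+1.
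\end{equation}
This defines a geometrically integral surface $S$ over $\CC(z)$, fibered in conics over the $\tau$-line. Equation \eqref{eq:Q} reads
$$(u-\xi v)(u+\xi v)=(s-2)(s-2-\ell).$$
So $K=L(\tau,\rho,\lambda,t)$ with $t=u-\xi v$. Since $K$ has transcendence degree $n+3$, the field $L$ is purely transcendental over $\CC$, the field $L(\tau,\rho,\lambda)$ is the function field of $S_L$, and $t$ is transcendental over it. It therefore suffices to show that $S$ is unirational over $\CC(z)$.

The surface $S$ contains the curve
$$\Gamma:\qquad \rho=\tau^2,\qquad p(z)\lambda^2+(2-4z)\tau^2+1=0.$$
It is isomorphic to a smooth affine conic, so it is rational over $\CC(z)$ by Tsen's theorem. It dominates the $\tau$-line. After base change to $\Gamma$, the conic bundle \eqref{eq:chatelet} has a section, and hence its total space is rational over $\CC(z)$. This total space dominates $S$.
\end{proof}

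\begin{lemma}\label{lem:fibers}
Let $d=4$. The general fibers of $x:X\rightarrow\PP^1$ and of $(x,z):X\rightarrow\PP^1\times\PP^1$ are rational.
\end{lemma}

\begin{proof}
Here $L=\CC(z)$. Give $x$ a general complex value. Then $u^2-xv^2$ is a product of two linear forms, so the fiber of $x$ is birational to the product of $\Aff^1$ with the surface \eqref{eq:conic} in the variables $z,\eta,\omega$. This surface is a conic bundle over the $z$-line, so it is rational by Tsen's theorem. If $z$ is also given a general value, the fiber is birational to the product of $\Aff^1$ with a smooth conic.
\end{proof}

\section{Symbols on the conic bundles}

Define rational functions on $X$ by
$$g_k=\frac{z_1-e_{1,k}}{z_1-e_{1,0}}\quad(1\leq k\leq r),\qquad h_i=\frac{z_i-e_{i,1}}{z_i-e_{i,0}}\quad(2\leq i\leq n),\qquad h=\frac{s-2}{s-1}.$$
In this section we study the symbols
$$\sigma_k=(x,g_k,h_2,\dots,h_n,h)\in H^{d-1}(\CC(X)),\qquad 1\leq k\leq r.$$
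For $d=4$ there are no functions $h_i$, and $\sigma_k=(x,g_k,h)$.

\subsection{Extension to the projective model}

\begin{theorem}\label{thm:extend}
Each $\sigma_k$ is the image of a class $\alpha_k\in H^{d-1}(X)$.
\end{theorem}

We first treat the factor $(x)$.

\begin{lemma}\label{lem:gamma}
The class $(x)$ extends to a class $\gamma\in H^1(X\setminus s^{-1}\{0,\infty\})$. Let $D$ be a component of $s^*(1)$, or a component of odd multiplicity of $s^*(2)$. Then $\gamma$ pulls back to zero on every resolution $\widetilde D$ of $D$.
\end{lemma}

\begin{proof}
Let $D$ be a prime divisor of $X$ with $\ord_D(s)=0$. If $\ord_D(x)>0$, then \eqref{eq:E} gives $\ord_D(x)=2\ord_D(y)$. If $\ord_D(x)<0$, it gives $3\ord_D(x)=2\ord_D(y)$. So the divisor of $x$ on the smooth variety $X\setminus s^{-1}\{0,\infty\}$ is divisible by $2$. Adjoining $\sqrt x$ therefore defines an \'etale double cover of this variety. Let $\gamma$ be its class.

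Now let $D$ be as in the statement, and let $K_D$ be the completion of $\CC(X)$ with respect to $\ord_D$. It suffices to show that $x$ is a square in $K_D$. Indeed, the double cover then splits over the generic point of $D$, and an \'etale cover of the smooth variety $\widetilde D$ which splits at the generic point is trivial.

Suppose first that $\ord_D(s-1)>0$. If $\ord_D(x-1)>0$, then $x$ is a square by Hensel's lemma. Otherwise $\frac{s-1}{x-1}$ has positive order, and we rewrite \eqref{eq:E} as
$$y^2=x\,(x-1)^2\Bigl(1-\frac{s-1}{x-1}\Bigr).$$
The last factor is a square in $K_D$, and hence so is $x$.

Suppose next that $\ord_D(s-2)$ is positive and odd. Then $s-2-\ell$ is a unit at $D$, so $u^2-xv^2$ has odd order by \eqref{eq:Q}. We know that $x$ has even order. If $x$ were not a square, then $K_D(\sqrt x)$ would be an unramified quadratic extension of $K_D$, and all its nonzero norms would have even order. Since $u^2-xv^2$ is such a norm, $x$ is a square.
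\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extend}]
Fix $k$ and write $h_1=g_k$. Put $\Sigma_0=\emptyset$ and $\Sigma_i=R_i\cup\{\infty\}$ for $1\leq i\leq n$, and let
$$M_i=X\setminus z_{i+1}^{-1}(\Sigma_i)\qquad(0\leq i\leq n).$$

\smallskip
\noindent{\bf Step 1}. We show by induction on $i$ that $(h_1,\dots,h_i)\in H^i(\CC(X))$ is the image of a class $\theta_i\in H^i(M_i)$. Start with $\theta_0=1$.

Let $i\geq1$. We apply Proposition \ref{prop:extension} with $M=M_i$, $f=z_i$ and $\Sigma=\Sigma_{i-1}$. For $\theta$ we take the restriction of $\theta_{i-1}$ to $M\setminus f^{-1}(\Sigma)=M_i\cap M_{i-1}$. We take $a,b$ so that $h_i=\frac{z_i-a}{z_i-b}$. They lie in $R_i$, hence not in $\Sigma_{i-1}$.

To check $(\ast)$, let $e\in\{a,b\}$ and let $D\subset M_i$ be a component of $z_i^*(e)$. On $M_i$ the function $z_{i+1}$ is regular and does not take the value $e$. So $z_i-z_{i+1}$ is a unit at the generic point of $D$. As $e$ is a simple root of $p_i$, equation \eqref{eq:C} gives
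$$\ord_D(z_i-e)=2\ord_D(w_i).$$
Thus $D$ has even multiplicity, and the proposition provides $\theta_i$.

\smallskip
\noindent{\bf Step 2}. Recall that $z_{n+1}=s$. We apply Proposition \ref{prop:extension} once more, with
$$M=X,\quad f=s,\quad\Sigma=\Sigma_n\cup\{0\},\quad a=2,\quad b=1,\quad\theta=\gamma\cup\theta_n.$$
Both $\gamma$ and $\theta_n$ are defined on $X\setminus s^{-1}(\Sigma)$, and $1,2\notin\Sigma$. By Lemma \ref{lem:gamma}, the class $\gamma$ vanishes on a resolution of each component of odd multiplicity of $s^*(1)$ and $s^*(2)$. Then so does $\theta$, and $(\ast)$ holds. Hence $\gamma\cup\theta_n\cup(h)$ extends to a class $\alpha_k\in H^{n+2}(X)=H^{d-1}(X)$.
\end{proof}

\subsection{Non-vanishing}
Modulo $\ell$, the roots of each $p_i$ come together in pairs, and so do the points $2$ and $2+\ell$. After this specialization the symbols are detected by residues.

\begin{theorem}\label{thm:nonzero}
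The classes $\sigma_1,\dots,\sigma_r\in H^{d-1}(\CC(X))$ are linearly independent over $\ZZ/2$.
\end{theorem}

\begin{proof}
Let $I\subseteq\{1,\dots,r\}$ be nonempty and put $g=\prod_{k\in I}g_k$. Suppose that
$$\sigma=\sum_{k\in I}\sigma_k=(x,g,h_2,\dots,h_n,h)$$
vanishes over $\CC(X)$.

\smallskip
\noindent{\bf Step 1}. Galois cohomology commutes with direct limits of fields. So $\sigma$ vanishes over $F(W)$ for some subfield $F\subset\CC$ that is finitely generated over $\QQ$. Extend the $\ell$-adic valuation of $\QQ$ to a discrete valuation of $F$: use the Gauss extension on a transcendence basis, and then extend to the remaining finite extension. Let $\mathcal O$ be the valuation ring, $\pi$ a uniformizer, and $\kappa$ the residue field, which has characteristic $\ell$.

The coordinate ring of $W_{\mathcal O}$ is noetherian and flat over $\mathcal O$. By Lemma \ref{lem:integral}, it is a domain in which $\pi$ generates a prime ideal. Its localization at this ideal is a discrete valuation ring with fraction field $F(W)$ and residue field $\kappa(W)$. All entries of $\sigma$ are units in this ring. By \eqref{eq:residue}, the symbol $\sigma$ vanishes over $\kappa(W)$, and hence over $\bar\kappa(W)$.

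\smallskip
\noindent{\bf Step 2}. In $\bar\kappa(W)$, put $w_i'=w_i/q_i(z_i)$, $u'=u/(s-2)$ and $v'=v/(s-2)$. Since $\ell=0$ in $\bar\kappa$, the defining equations become
\begin{equation}\label{eq:special}
y^2=x(x-1)(x-s),\qquad (w_i')^2=z_i-z_{i+1},\qquad (u')^2=x(v')^2+1.
\end{equation}
They define a finite cover $W'$ of the affine space with coordinates $x,s,v',z_1,\dots,z_n$, and the function field of $W'$ is $\bar\kappa(W)$.

Choose $k\in I$, and consider the line
$$\Lambda:\qquad s=2,\qquad v'=0,\qquad z_1=e_{1,k},\qquad z_i=e_{i,1}\quad(2\leq i\leq n)$$
in this affine space. Its function field is $\bar\kappa(x)$. The numbers $0$, $1$, $2$ and $e_{i,j}$ are pairwise distinct in $\bar\kappa$. Hence $v',g,h_2,\dots,h_n,h$ is a regular system of parameters at the generic point of $\Lambda$. For the same reason, the right hand sides of \eqref{eq:special} are units at that point, so $W'$ is \'etale over it.

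A point of $W'$ above the generic point of $\Lambda$ has residue field
$$E=\bar\kappa(x)\bigl(\sqrt{x(x-1)(x-2)}\bigr).$$
Its completed local ring is, as a $\bar\kappa(x)$-algebra, the power series ring over $E$ in the parameters above. We obtain an embedding
$$\bar\kappa(W)\hookrightarrow E((v'))((g))((h_2))\cdots((h_n))((h)).$$
Apply \eqref{eq:residue} successively to the uniformizers $h,h_n,\dots,h_2,g$. This takes $\sigma$ to $(x)\in H^1\bigl(E((v'))\bigr)$. As $\sigma=0$, the element $x$ is a square in $E((v'))$, and hence in $E$. But neither $x$ nor $(x-1)(x-2)$ is a square in $\bar\kappa(x)$, so $x$ is not a square in $E$. This is a contradiction.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $X$ be the variety of Section 3. It is defined over $\QQ$, and it is unirational by Lemma \ref{lem:unirational}, hence rationally connected. Let $A\subseteq H^{d-1}(X)$ be generated by the classes $\alpha_1,\dots,\alpha_r$ of Theorem \ref{thm:extend}. By Theorem \ref{thm:nonzero}, we have $A\cong(\ZZ/2)^r$, and $A$ injects into $H^{d-1}(\CC(X))$. This is (1). Part (2) follows from Corollary \ref{cor:criterion}.
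\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $d=4$ in the construction above. The class of a codimension two cycle vanishes on the complement of its support. So Theorem \ref{thm:A}(2) shows that $\delta$ is injective on $A$, and that no nonzero element of $\delta(A)\subseteq H^4(X,\ZZ)$ is algebraic. This proves (1). Part (3) is Lemma \ref{lem:fibers}.

For (2), let $f:\fX\rightarrow B$ be the family, with $\fX_0=X$. The torsion subsheaf of $R^4f_*\ZZ$ is a local system of finite groups. Replace $B$ by a resolution, then by a connected finite \'etale cover, and replace $0$ by a point above it. We may thus assume that this local system is constant. Each nonzero $c\in\delta(A)$ then determines a nonzero torsion class $c_b\in H^4(\fX_b,\ZZ)$ for every $b\in B$.

Pairs $(Z^+,Z^-)$ of effective codimension two cycles in the fibers of $f$ are parametrized by countably many connected schemes that are projective over $B$. On each of them, $[Z^+]-[Z^-]$ is a section of the pullback of $R^4f_*\ZZ$. So the equality $[Z^+]-[Z^-]=c_b$ holds either everywhere or nowhere on such a scheme. It follows that the set of $b$ for which $c_b$ is algebraic is a countable union of Zariski closed subsets of $B$. By (1), none of them contains $0$, so they are all proper. Taking the union over all nonzero $c\in\delta(A)$ proves (2).
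\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Let $2\leq k\leq d-2$. Let $c$ be a non-algebraic torsion class on a fourfold $X$ as in Theorem \ref{thm:B}, and let $H$ be the hyperplane class of $\PP^{d-4}$. On $X\times\PP^{d-4}$, consider the torsion class $c\times H^{k-2}$ of degree $2k$. Multiplying it by $H^{d-2-k}$ and pushing forward to $X$ gives $c$. Hence it is not algebraic.

Conversely, there is no torsion in degrees $0$ and $2d$, and torsion classes of degree $2$ are algebraic by the Lefschetz theorem on $(1,1)$-classes. By \cite[Theorem 1.1]{HW26}, every class in $H^{2d-2}(Y,\ZZ)$ is algebraic when $Y$ is a smooth projective rationally connected variety of dimension $d$.
\end{proof}

\end{document}
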